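# Volume growth and random walk exponents of critical Fortuin–Kasteleyn planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $q\in(0,4)$, we prove that balls of radius $r$ in the infinite critical FK planar map have volume $r^{d_\gamma+o(1)}$, where $d_\gamma$ is the dimension of the corresponding Liouville quantum gravity metric. The map with $n$ edges has diameter $n^{1/d_\gamma+o(1)}$. Simple random walk has spectral dimension $2$ and displacement exponent $1/d_\gamma$. The case $q=1$ proves the conjecture of Benjamini and Curien that the displacement exponent of the uniform infinite planar quadrangulation is $1/4$.

## 1. Introduction

Fix $q\in(0,4)$. Sample a rooted planar map $M_n$ with $n$ edges, together with a subset of its edges, with weight $q^{\#\mathrm{loops}/2}$. The loops are the interfaces between primal and dual clusters. Let $M$ be the local limit of $M_n$ [Sh, Ch], and let $Q$ be its vertex–face incidence quadrangulation.

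Define $\gamma\in(\sqrt2,2)$ by $q=2+2\cos(\pi\gamma^2/2)$. Let $d=d_\gamma>2$ be the dimension of $\gamma$-Liouville quantum gravity (LQG) [DG]. For $q=1$ we have $d=4$, and $Q$ is the uniform infinite planar quadrangulation (UIPQ).

### Previous results

Gwynne, Holden and Sun [GHS] used strong Gaussian approximation to compare the mated-CRT map with maps encoded by walks with *independent* increments. This class includes the uniform infinite triangulation and tree-weighted maps. For these maps, Ding and Gwynne [DG] obtained the volume exponent $d_\gamma$, Gwynne and Miller [GM] the spectral dimension $2$, and Gwynne and Hutchcroft [GH] and Lee [L2] the displacement exponent $1/d_\gamma$.

The walk encoding an FK map has dependent increments, so these results do not apply to it. Holden's recent embedding theorem [Ho] also uses independent increments. The general exponent theorem of Bäumler and Hutchcroft [BH] assumes exact self-similarity and independence.

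For FK maps, the known results include convergence of the encoding walk [Sh], loop exponents [BLR, GMaS], local estimates [GS], and recurrence [Ch]. For $q=1$ the distance exponent is classical [CS, CD]. To my knowledge it had not been determined for any other $q\in(0,4)$.

On the UIPQ, Benjamini and Curien [BC] bounded the displacement exponent by $1/3$ and conjectured the value $1/4$. Curien and Marzouk [CM] improved the bound slightly, and Lee [L1] showed that the spectral dimension is at most $2$. The resistance and displacement exponents of the UIPQ are listed as open in [L2].

### New results

A family of events indexed by $N$ holds *with overwhelming probability* (w.o.p.) if the failure probability is *negligible*, meaning $O(N^{-A})$ for every $A$. Let $\Gamma$ be either $M$ or $Q$, with root vertex $o$, and let $B_r$ be the ball of radius $r$ about $o$.

**Theorem 1.** For every $q\in(0,4)$ and $\varepsilon\in(0,1)$, w.o.p. as $r\to\infty$,
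$$r^{d-\varepsilon}\le |B_r|\le r^{d+\varepsilon},$$
$$r^{-\varepsilon}\le R_{\rm eff}(B_{r^{1-\varepsilon}}\leftrightarrow B_r^c)\le R_{\rm eff}(o\leftrightarrow B_r^c)\le r^{\varepsilon}.$$

**Theorem 2.** Let $(\mathsf w_n)$ be simple random walk on $\Gamma$ from $o$, with transition matrix $P$. Almost surely,
$$P^{2n}(o,o)=n^{-1+o(1)},\qquad \max_{k\le n}\operatorname{dist}(o,\mathsf w_k)=n^{1/d+o(1)}.$$
Also $\operatorname{dist}(o,\mathsf w_n)=n^{1/d+o(1)}$ in probability. In particular, the UIPQ has spectral dimension $2$ and displacement exponent $1/4$.

**Theorem 3.** For every $q\in(0,4)$ and $\varepsilon>0$, the following hold w.o.p. as $n\to\infty$.

- The diameter of $M_n$ lies in $[n^{1/d-\varepsilon},n^{1/d+\varepsilon}]$.
- Every ball in $M_n$ of radius $r\in[1,n^{1/d}]$ has between $n^{-\varepsilon}r^d$ and $n^\varepsilon r^d$ vertices.
- The effective resistance between any two vertices of $M_n$ is at most $n^\varepsilon$.

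### Method

Gwynne and Sun [GS] obtain local estimates for the FK walk by cutting its word into independent pieces. For the empty-word exponent [GS, §5.3] they use pieces of lengths $n^{2\xi^k}$. The fluctuations of each piece then dominate the dependence error left by the previous one.

We use such a cascade to prove a local limit upper bound with constant $1+o(1)$, uniformly in the past (Section 5). This bound can be multiplied over polynomially many time points. A ball in the map coarse-grained at scale $m$ can be computed by inspecting the walk at few, adaptively chosen times. Hence estimates for the mated-CRT map transfer to such balls, up to a radius that is a small power of $m$ (Section 6). Iteration removes the coarse-graining (Section 7).

The comparison with the mated-CRT map follows the approach of [GHS]. The use of roundness of SLE cells to bound energies comes from [GMiS, GM].

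## 2. Setting and quoted results

### The walk

Put $p=\sqrt q/(2+\sqrt q)$. Let $(X_t)_{t\in\mathbb Z}$ be i.i.d. letters:

- a burger of type $1$ or $2$, with probability $1/4$ each;
- an order of type $1$ or $2$, with probability $(1-p)/4$ each;
- a flexible order, with probability $p/2$.

An order consumes the most recent remaining burger of its type, or of either type if it is flexible. Almost surely every letter is matched [Sh].

Set $Z_0=0$. Let $Z_t-Z_{t-1}$ be the $i$th unit vector if $X_t$ is a burger of type $i$, and its negative if $X_t$ consumes such a burger. Interpolate linearly. Let $W$ be two-sided Brownian motion with covariance
$$\Sigma=\tfrac12\begin{pmatrix}1-p&p\\p&1-p\end{pmatrix}.$$

The reduced word $X(1,n)$ consists of the letters of $X_1\cdots X_n$ not matched within $[1,n]$. Let $F_n$ be its number of flexible orders. We use the following results.

**(A1)** [Sh, Theorem 2.5 and Lemma 3.13] The vectors $Z_n/\sqrt n$ converge in law to $N(0,\Sigma)$, and $\mathbb P(|X(1,n)|>x\sqrt n)\le Ce^{-x/C}$.

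**(A2)** [GMaS, Corollary 6.2, as numbered in GS] For some $\nu\in(0,1/2)$, w.o.p. $F_n\le n^\nu$.

**(A3)** [GS] For some $C$ and all large $n$, $\mathbb P(X(1,2n)=\emptyset)\ge n^{-C}$.

**(A4)** [Za] Consider $L$ i.i.d. centred vectors $\xi_k\in\mathbb R^2$ with identity covariance and $\mathbb E e^{|\xi_1|/\tau}\le2$. Their sum can be coupled with an $N(0,LI)$ vector so that the difference exceeds $C\log L+x$ with probability at most $Ce^{-x/C}$. Here $C$ depends only on $\tau$.

### The maps

For a continuous path $z=(z^1,z^2)$, write $s\sim_i t$ if $z^i_s=z^i_t$ is the minimum of $z^i$ between $s$ and $t$. Let $\mathcal G(z)$ be the simple graph on $\mathbb Z$ in which distinct $j,k$ are adjacent if $s\sim_i t$ for some $i$, some $s\in[j,j+1]$ and some $t\in[k,k+1]$. The graph $\mathcal G(W)$ is the mated-CRT map.

For $z=Z$ and $t\in\mathbb Z$, let $v_i(t)\subset\mathbb Z$ be the $\sim_i$-class of $t$. The Mullin–Sheffield bijection [Sh, Ch] gives the following description.

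- The vertices of $Q$ are the classes of both types. Each $t\in\mathbb Z$ gives one edge $\{v_1(t),v_2(t)\}$.
- The vertices of $M$ are the classes of type $1$. Each pair of matched steps $[s,s+1]$, $[t,t+1]$ gives one edge $\{v_1(s),v_1(t)\}$. A class $w$ of type $2$ is a face of $M$, with corners $v_1(t)$, $t\in w$.
- Conditionally on $X(1,2n)=\emptyset$, the steps in $[0,2n]$ encode a copy of $M_n$.

In both maps, the degree of a vertex is its size as a class. We root $M$ at $v_1(0)$, and $Q$ at a uniform choice of $v_1(0)$ and $v_2(0)$.

### Continuum results

Write $\Delta(z,r)$ for an open Euclidean disc, and let $\mathbb U=\overline{\Delta(1/2,1/4)}$. Take a $\gamma$-quantum cone in the circle average embedding, with area measure $\mu$ and metric $D$. The metric $D$ is a length metric inducing the Euclidean topology.

Let $\eta:\mathbb R\to\mathbb C$ be an independent space-filling $\mathrm{SLE}_{16/\gamma^2}$ from $\infty$ to $\infty$, parametrized by $\mu$-area. Its multiple points have zero Lebesgue area. The following hold almost surely.

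**(B1)** [DMS] The boundary length process is a constant multiple of a Brownian motion $W$ as above. Moreover, $\eta(s)=\eta(t)$ exactly when $s$ and $t$ are linked by a finite chain of the relations $\sim_1,\sim_2$ of $W$.

**(B2)** [GSu, Theorem 1.4] The curve $\eta$ is locally Hölder continuous for $D$, with every exponent below $1/d$.

**(B3)** [AFS, Theorem 1.1] For every $\delta>0$ and all small $s$, each $D$-ball of radius $s$ centred in $\mathbb U$ has mass at most $s^{d-\delta}$. The cited theorem concerns the whole-plane Gaussian free field. It applies because, in the unit disc, the cone field is such a field minus $\gamma\log|\cdot|$.

**(B4)** [GHM, Proposition 3.4 and Remark 3.9] For every $\delta>0$ and all small $r$, each segment of $\eta$ in the unit disc with diameter at least $r$ contains a disc of radius $r^{1+\delta}$.

We also use the standard bound $\mu(\Delta(z,r))\le r^{1/\beta}$ for $z\in\mathbb U$ and small $r$, where $\beta=\beta(\gamma)>0$. It follows from a moment of order slightly above $1$ and the Borel–Cantelli lemma.

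## 3. Regular graphs

Our graphs on $\mathbb Z$ are locally finite, contain all edges $\{x,x+1\}$, and are stationary under shifts. Write $B(x,r)$ for a closed ball. Let $\mathcal E(f;S)$ be the sum of $(f(x)-f(y))^2$ over edges with both ends in $S$, and let $\mathcal E(f)=\mathcal E(f;\mathbb Z)$. Primes denote the same objects for a graph $G'$.

**Definition.** A sequence of such graphs, with a parameter $K\to\infty$, is *$K$-regular* if for every small $\varepsilon>0$ the following hold w.o.p. Here $\mathbb B=B(0,K^{1/d+\varepsilon})$.

- **(R1)** $[0,K]\subset\mathbb B$.
- **(R2)** $|B(0,r)|\le K^\varepsilon r^d$ for $1\le r\le K^{1-\varepsilon}$.
- **(R3)** $(\operatorname{osc}_{[0,K]}f)^2\le K^\varepsilon\mathcal E(f;\mathbb B)$ for every $f$.
- **(R4)** Some $\chi:\mathbb Z\to[0,1]$ equals $1$ on $[0,K]$, vanishes off $\mathbb B$, and has $\mathcal E(\chi)\le K^\varepsilon$.

These conditions depend only on the graph induced on $B(0,K)$, with its integer labels.

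**Lemma 4 (spreading).** If $\mathcal B\subset\mathbb Z$ is jointly stationary with $G$, then for all $r,V>0$,
$$\mathbb P(B(0,r)\cap\mathcal B\ne\emptyset)\le\mathbb P(|B(0,2r)|>V)+V\,\mathbb P(0\in\mathcal B).$$

*Proof.* If $|B(0,2r)|\le V$, then $|B(x,r)|\le V$ for every $x\in B(0,r)$. By stationarity,
$$\sum_x\mathbb P\big(x\in\mathcal B,\ |B(x,r)|\le V,\ 0\in B(x,r)\big)=\mathbb E\big[|B(0,r)|;\ 0\in\mathcal B,\ |B(0,r)|\le V\big].$$
The right side is at most $V\,\mathbb P(0\in\mathcal B)$. ∎

Under (R2), a property holding w.o.p. at $0$ therefore holds w.o.p. at every vertex of $B(0,K^{1-\varepsilon})$. We call this *spreading* the property.

**Lemma 5 (comparison).** Let $G,G'$ be jointly stationary. Suppose that for every $\delta>0$, w.o.p.,
$$B(0,1)\subset B'(0,K^\delta),\qquad B'(0,1)\subset B(0,K^\delta).$$
If $G$ is $K$-regular, so is $G'$.

*Proof.* Spread both inclusions and (R2) over $B(0,K^{1-\delta})$. For $r\le K^{1-2\delta}$, each of $B(0,r)$ and $B'(0,r)$ then lies in the other graph's ball of radius $rK^\delta$. This gives (R1) and (R2).

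Replace each edge of either graph inside $B(0,K^{3/4})$ by a path of length at most $K^\delta$ in the other graph. The path stays within $G$-distance $K^{2\delta}$ of the replaced edge. By (R2), each edge is used by at most $K^{O(\delta)}$ paths. Cauchy–Schwarz gives, for $1\le r\le K^{2/3}$,
$$\mathcal E(f;B(0,r))\le K^{O(\delta)}\mathcal E'(f;B'(0,2rK^\delta)),$$
and the same with the graphs interchanged. This gives (R3) and (R4). ∎

## 4. The mated-CRT map is regular

**Proposition 6.** The graph $\mathcal G(W)$ is $K$-regular as $K\to\infty$.

*Proof.* Fix an integer $C>2d$ and a small $\delta>0$. Put $n=K^C$, $\lambda=K^\delta$ and $G=\mathcal G(W(\cdot/n))$. Choose a nondegenerate compact interval $J$ with rational endpoints such that $\eta(J)\subset\operatorname{int}\mathbb U$.

Steps 1–4 prove the following statement.

$(*)$ Almost surely, for all large $K$, conditions (R1)–(R4) hold in $G$ around every integer $x\in nJ$, with $\varepsilon=O(\delta)$. Moreover (R2) holds up to $r=2K$.

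The constants in $O(\delta)$ and $\lambda^{O(1)}$ depend only on $d$. Since $K^2n^{-1/d}\to0$, the cells and discs considered below lie in $\mathbb U$ and have diameter $o(1)$.

**Step 1: distances.** Identify the vertex $y$ with the *cell* $c_y=\eta([y/n,(y+1)/n])$. By (B1), adjacent cells intersect, and the cells containing a given point form a connected subgraph. Hence the cells meeting any compact connected set form a connected subgraph.

Let $D_n=n^{1/d}D$. Apply (B2)–(B4) with exponent errors much smaller than $\delta/C$. For large $K$ we obtain:

(a) A union of $k\le2K$ consecutive cells has $D_n$-diameter at most $\lambda k^{1/d}$.

(b) A $D_n$-ball of radius $r\in[1,K^2]$ meets at most $\lambda r^d$ cells. Here we use that each cell has mass $1/n$.

(c) Cells have Euclidean diameter at least $n^{-\beta}$. If $r\ge n^{-\beta}/100$ is small, a segment of $\eta$ through $z$ of diameter at least $r$ covers area at least $r^2/\lambda$ in $\Delta(z,r)$.

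By (a) and (b), $|B(x,r)|\le\lambda^{d+1}(r+1)^d$ for $r\le2K$. This is (R2). For the same reason, all degrees below are at most $\lambda^{O(1)}$.

Covering a near-geodesic by unit $D_n$-balls and using (b) gives
$$\operatorname{dist}_G(x,y)\le\lambda\,(D_n(z,w)+3)\qquad(z\in c_x,\ w\in c_y,\ D_n(z,w)\le K).\tag{1}$$
Together with (a), this proves (R1).

**Step 2: a cover by few discs.** Put $R=K^{1/d}$ and $H=\bigcup_{y=x}^{x+K}c_y$. Call the sets $\eta([jK/n,(j+1)K/n])$ *big cells*. Let $\mathcal N$ be the set of big cells within $D_n$-distance $\lambda^4R$ of $\eta(x/n)$. By (a) and (b), $|\mathcal N|\le\lambda^{O(1)}$. Define the $1$-Lipschitz function
$$\rho(z)=\min_{\sigma\in\mathcal N}\max_{w\in\sigma}|z-w|.$$
For any fixed $w_\sigma\in\sigma$, the inner maximum is at least $\max(|z-w_\sigma|,n^{-\beta}/2)$. Therefore
$$\int_{\mathbb U}\rho^{-2}=O(|\mathcal N|\log n)\le\lambda^{O(1)}.\tag{2}$$

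For $z\in H$, we claim that $\Delta(z,\rho(z)/2)$ lies within $D_n$-distance $\lambda^3R$ of $z$. A member of $\mathcal N$ meeting this disc has diameter at least $\rho(z)/2$. By (c), it covers area at least $\rho(z)^2/(4\lambda)$ in $\Delta(z,\rho(z))$. So there are at most $4\pi\lambda$ such members.

If the claim failed, some straight segment in the disc, started at $z$, would reach $D_n$-distance $\lambda^3R$ from $z$. Stopped at that point, it is covered by those members of $\mathcal N$. By (a), its $D_n$-diameter is then at most $4\pi\lambda^2R$, a contradiction.

By the Vitali lemma, $H$ is covered by discs $\Delta_j=\Delta(z_j,r_j)$ with $z_j\in H$ and $r_j=\rho(z_j)/4$, such that the discs $\Delta(z_j,r_j/5)$ are disjoint. Each smaller disc contributes at least an absolute constant to (2). Hence there are at most $\lambda^{O(1)}$ discs. By the claim and (1), all cells meeting $\Delta(z_j,2r_j)$ belong to $B(x,\lambda^5R)$.

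We also record a consequence of (c). For small $t\ge n^{-\beta}/100$, comparing areas in $\Delta(w,2t)$ gives
$$\sum_{c\,:\,c\cap\Delta(w,t)\ne\emptyset}\min\Big(1,\frac{\operatorname{diam}c}{t}\Big)^2\le4\pi\lambda.\tag{3}$$

**Step 3: (R4).** Let $\psi_j$ be the radial $(1/r_j)$-Lipschitz function equal to $1$ on $\Delta_j$ and to $0$ off $\Delta(z_j,2r_j)$. Set $\chi_j(c)=\max_c\psi_j$.

Adjacent cells share a point. So the difference of $\chi_j$ across an edge is at most the larger oscillation of $\psi_j$ on the two cells. By (3) and the degree bound, $\mathcal E(\chi_j)\le\lambda^{O(1)}$. Take $\chi=\max_j\chi_j$, whose energy is at most $\sum_j\mathcal E(\chi_j)$.

**Step 4: (R3).** Fix $j$ and a function $f$. Let $V$ be uniform in $\Delta_j$, and let $c(V)$ be its cell. Given a cell $c_*$ meeting $\Delta_j$, choose $w\in c_*\cap\Delta_j$.

The direction of $V-w$ has bounded density. Hence the probability $p(c)$ that the segment $[w,V]$ meets a cell $c$ is $O(\min(1,\operatorname{diam}c/\operatorname{dist}(w,c)))$. Apply (3) at $O(\log n)$ dyadic scales, starting with $t=n^{-\beta}$, where every term equals $1$. This gives $\sum_cp(c)^2=O(\lambda\log n)$.

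Let $\nabla(c)$ be the largest absolute difference of $f$ along an edge from $c$ to a cell meeting $\Delta_j$. The cells meeting $[w,V]$ form a connected subgraph, so
$$|f(c_*)-\mathbb E_Vf(c(V))|^2\le\Big(\sum_cp(c)\nabla(c)\Big)^2\le\lambda^{O(1)}\mathcal E(f;B(x,\lambda^5R)).$$
This bounds the oscillation of $f$ over the cells meeting $\Delta_j$. The union of the discs is connected, and intersecting discs meet a common cell. Summing over $j$ proves (R3), and hence $(*)$.

**Step 5: overwhelming probability.** Suppose an event $E_K$ is determined by the increments of $W$ on $[-K^{C_1},K^{C_1}]$. Suppose also that it forces one of the estimates in $(*)$ to fail around $0$ in $\mathcal G(W)$. We claim that $\mathbb P(E_K)$ is negligible.

Otherwise $\mathbb P(E_K)\ge K^{-A}$ for some $A$ and infinitely many $K$. Take $C>C_1+A+2d+1$. For every fixed rational interval $J$, the set $nJ$ contains at least $K^{A+1}$ integers with disjoint time windows, for large $K$. Apply independence and Borel–Cantelli to $\sqrt n\,W(\cdot/n)$. Almost surely, a shift of $E_K$ occurs in $nJ$ for all large $K$ in this sequence. This contradicts $(*)$.

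Now let $T=K^{C_2}$ for an integer $C_2$. Obtain $G_T$ from $\mathcal G(W)$ by deleting the edges $\{x,y\}$ with $|x-y|>T$, and call their endpoints *long*. The event that $0$ is long has probability $O(T^{-1/2})$. By recurrence of each coordinate, it is determined up to a null set by the increments on $[-T-2,T+2]$.

By the claim, $|B_{G_T}(0,2K)|\le K^{d+1}$ w.o.p. By Lemma 4, $B_{G_T}(0,K)$ contains a long vertex with probability $O(K^{d+1}T^{-1/2})$. If it contains none, it agrees with the ball of $\mathcal G(W)$.

The claim also applies to the event that this ball has no long vertex and one of (R1)–(R4) fails. Since $C_2$ and $\delta$ are arbitrary, the proposition follows. ∎

## 5. A local limit bound uniform in the past

**Lemma 7.** There is $b\in(0,1/4)$ with the following property. For each $\ell$ there are an $N(0,\ell\Sigma)$ vector $g$ and an event $\Omega_\ell$, holding w.o.p., such that
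$$|Z_\ell-g|\le\ell^{1/2-b}\quad\text{on }\Omega_\ell.$$
Both $g$ and $\Omega_\ell$ depend only on $X_1,\dots,X_\ell$ and independent auxiliary randomness.

*Proof.* Define $\xi_n$ like $Z_n$, but give each flexible order of $X(1,n)$ the increment $(-\frac12,-\frac12)$. Then $\xi_n$ depends only on $X_1,\dots,X_n$, and
$$|Z_n-\xi_n|\le F_n,\qquad|\xi_n|\le|X(1,n)|.$$
The sum of the coordinates of $\xi_n$ is centred, so $\mathbb E\xi_n=0$ by symmetry. By (A1) and (A2), the vectors $\xi_n/\sqrt n$ have uniformly exponential tails, and $\Sigma_n:=\operatorname{Cov}(\xi_n)/n\to\Sigma$.

The vector $\xi_{2n}$ differs from a sum of two independent copies of $\xi_n$ by $O(n^\nu)$ in $L^2$. Hence $\Sigma_{2n}-\Sigma_n=O(n^{\nu-1/2})$. Summing along $n,2n,4n,\dots$ gives $\Sigma_n=\Sigma+O(n^{\nu-1/2})$.

Put $\vartheta=(1/2-\nu)/2$, $L=\lfloor\ell^\vartheta\rfloor$ and $n=\lfloor\ell/L\rfloor$. Cut the word into $L$ blocks of length $n$ and a remainder shorter than $L$. Apply (A4) to the copies of $(n\Sigma_n)^{-1/2}\xi_n$ from these blocks. It gives a standard normal vector $\mathsf n$ such that their sum is w.o.p. within $\log^2\ell$ of $\sqrt L\,\mathsf n$.

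Let $\Omega_\ell$ be the event that this holds, that $|\mathsf n|\le\log\ell$, and that each reduced block has at most $n^\nu$ flexible orders. Set $g=(\ell\Sigma)^{1/2}\mathsf n$. On $\Omega_\ell$,
$$|Z_\ell-g|=O\big(Ln^\nu+\sqrt n\log^2\ell+\sqrt\ell\,n^{\nu-1/2}\log\ell\big).$$
So $b=\vartheta/3$ works for large $\ell$. For the remaining $\ell$, take $\Omega_\ell=\emptyset$. ∎

Let $\phi_t$ be the density of $N(0,t\Sigma)$. Put $z^{(m)}_t=m^{-1/2}Z_{mt}$ and $\sigma=m^{-b/2}$. Let $(u_k)_{k\in\mathbb Z}$ be i.i.d. uniform on $[-\sigma,\sigma]^2$ and independent of the word. Define
$$Y_k=z^{(m)}_k+u_k.$$

**Proposition 8.** Fix $A$, and let $m$ be large. Let $t_0<\dots<t_s$ be integers whose gaps $k_j=t_j-t_{j-1}$ are at most $m^A$. On the set where $|x_j|\le A\sqrt{k_j\log m}$ for all $j$, the joint density of $(Y_{t_j}-Y_{t_{j-1}})_{j=1}^s$ is at most
$$(1+m^{-b/5})^s\prod_{j=1}^s\phi_{k_j}(x_j).$$

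*Proof.* By stationarity and successive conditioning, it suffices to treat $Y_k-Y_0$ conditionally on $u_0$ and $(X_t)_{t\le0}$. All bounds below are uniform in this conditioning.

Let $n_0=mk$ and $n_{j+1}=\lceil n_j^{1-b}\rceil$. Stop at the first $J$ with $n_J\le m$. Then $J=O_A(1)$ and $n_J\ge m^{1-b}$. Cut $[0,mk]$ into consecutive intervals of lengths $\ell_j=n_j-n_{j+1}$ for $j<J$, and $\ell_J=n_J$. Each $\ell_j$ lies in $[n_j/2,n_j]$.

By Lemma 7, the increment of $Z$ on the $j$th interval is $g_j+e_j$. Here $g_j$ has law $N(0,\ell_j\Sigma)$ and is independent of $(g_i,e_i)_{i<j}$. Also $|e_j|\le n_j^{1/2-b}$ w.o.p. For $j<J$ this bound implies
$$|e_j|\le2m^{-b/2}\sqrt{\ell_{j+1}}.$$
Thus each error is small compared with the next Gaussian.

For $t\ge1$ and $|e|\le2m^{-b/2}\sqrt t$, we have
$$\phi_t(y-e)\le(1+m^{-b/3})\phi_t(y)+\exp(-c\log^2m)\tag{4}$$
for a constant $c>0$. Use the ratio of the densities when $|y|\le\sqrt t\log m$, and Gaussian decay otherwise.

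Let $f_j$ be the density of $S_j=g_j+\sum_{i<j}(g_i+e_i)$. By (4),
$$f_{j+1}(x)=\mathbb E\,\phi_{\ell_{j+1}}(x-S_j-e_j)\le(1+m^{-b/3})(f_j*\phi_{\ell_{j+1}})(x)+\text{negligible}.$$
Since $f_0=\phi_{\ell_0}$, it follows that $f_J\le(1+m^{-b/3})^J\phi_{mk}$ up to a uniformly negligible term.

The density of $Y_k-Y_0$ at $x$ equals
$$(2\sigma)^{-2}\,\mathbb P\big(z_k^{(m)}\in x+u_0+[-\sigma,\sigma]^2\big).$$
W.o.p., $z_k^{(m)}$ is within $m^{-b}$ of $S_J/\sqrt m$. Enlarging the square by $m^{-b}$ multiplies its area by $1+O(m^{-b/2})$. On the enlarged square, $\phi_k=(1+O(\sigma\sqrt{\log m}))\phi_k(x)$. Finally, $\phi_k(x)\ge m^{-O_A(1)}$ absorbs the negligible terms. The total factor is $1+O(m^{-b/3})$. ∎

## 6. The coarse-grained FK map is regular

Put $a=b/(5(2d+3))$. Throughout this section, $m^{a/2}\le K\le m^a$.

### A graph determined by integer times

Let $y$ be $Y$ or $W|_{\mathbb Z}$. In each coordinate its values are almost surely distinct. Let $\tau_i^+(k)$ be the first $l>k$ with $y^i_l<y^i_k$, and let $\tau_i^-(k)$ be the last $l<k$ with this property. Let $\mathcal H(y)$ be the simple graph with edges $\{k,k+1\}$ and $\{k,\tau_i^+(k)\}$.

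**Lemma 9.** For $(z,y)=(W,W|_{\mathbb Z})$ or $(z^{(m)},Y)$, the graphs $\mathcal G(z)$ and $\mathcal H(y)$ satisfy the inclusions in Lemma 5.

*Proof.* Fix a small $\delta>0$ and an integer $A$. Put $\Lambda=\lceil K^\delta\rceil$ and $h=100\Lambda$. Define the pseudometric
$$d_i(s,t)=z^i_s+z^i_t-2\min_{[s,t]}z^i,$$
and let $N_i(j)$ be the set of integers $k\ge j$ with $d_i(j,k)\le h$. We need three estimates. We prove them for $z^{(m)}$; the Brownian case is the same without error terms.

(i) W.o.p., $\operatorname{osc}_{[0,1]}z^i\le\Lambda$. Apply Lemma 7 for $\sqrt m\le\ell\le m$, and use $|Z_\ell|\le\ell$ for smaller $\ell$.

(ii) W.o.p., $|N_i(0)|\le h^3$. Consider successive stopping times in $N_i(0)$, each the first one at least $h^2$ after the previous one. By Lemma 7, each is followed, with conditional probability bounded below, by a drop of more than $2h$ within time $h^2$. After such a drop $N_i(0)$ has no further element. So the number of these stopping times has an exponential tail.

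(iii) There is $T=K^{O_A(1)}$ such that, with probability $1-O(K^{-A})$, each coordinate is below $-K$ at some integer in $[0,T]$ and at some integer in $[-T,0]$. Take $L=K^{2A}$ consecutive intervals of length $\ell$, where $\ell\ge K^2$ is a power of $K$ with $\ell^b\ge L$. By Lemma 7, the increments of $z$ are independent Gaussians up to a total error of $\sqrt\ell$, w.o.p. The Gaussian walk stays above $-2\sqrt\ell$ with probability $O(L^{-1/2})$. This argument works in either time direction.

Assume (iii), and assume (i) and (ii) at all integer shifts of size at most $T+2$. This has probability $1-O(K^{-A})$.

Let $j<k$ be adjacent in either graph, with one of them equal to $0$. By (iii), both lie in $[-T-1,T]$. By (i) and $|y^i-z^i|\le1$, we have $d_i(j,k)\le10\Lambda$ for some $i$. We join $j$ to $k$ within $N_i(j)\cup N_i(k)$ in both graphs.

*In $\mathcal G(z)$.* Let $u$ be the first time at or after $k$ when $z^i$ equals $\min_{[j,k]}z^i$. By (iii), $u\le T$. For $x\in\{j,k\}$, consider the closed set
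$$\{t\in[x,u]:z^i_t=\min_{[x,t]}z^i\}.$$
It contains $x$ and $u$, and the ends of each of its gaps are $\sim_i$-related. Its integer parts therefore form a connected subgraph. They lie in $N_i(x)$, because $d_i(x,t)\le10\Lambda$ on this set.

*In $\mathcal H(y)$.* Let $l$ be the first integer after $k$ with $y^i_l<\min_{[j,k]}y^i$. Again $l\le T$. Iterating $\tau_i^+$ from $x\in\{j,k\}$ reaches $l$. The iterates are record lows, and $y^i_l\ge\min_{[j,k]}y^i-\Lambda-2$. By (i), they all lie in $N_i(x)$.

Both distances are thus at most $2h^3$. Since $\delta$ and $A$ are arbitrary, the lemma follows. ∎

In particular, $\mathcal H(W):=\mathcal H(W|_{\mathbb Z})$ is $K$-regular as $K\to\infty$.

### Computing a ball with few queries

Let $\mathsf B(y)$ be the labelled graph induced by $\mathcal H(y)$ on its ball of radius $K$ about $0$.

**Proposition 10.** For every $A$, uniformly over sets $\mathcal A$ of finite labelled graphs,
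$$\mathbb P(\mathsf B(Y)\in\mathcal A)\le3\,\mathbb P(\mathsf B(W)\in\mathcal A)+O(m^{-A}).$$

*Proof.* The integers $j$ with $\tau_i^+(j)=k$ are exactly the terms of
$$k-1,\quad\tau_i^-(k-1),\quad\tau_i^-(\tau_i^-(k-1)),\ \dots$$
that exceed $\tau_i^-(k)$. So the neighbours of $k$ can be listed with at most $4+2\deg k$ evaluations of the functions $\tau_i^\pm$. They all lie between $\min_i\tau_i^-(k)$ and $\max_i\tau_i^+(k)$.

In $\mathcal H(W)$, w.o.p. $|B(0,2K+2)|\le K^{d+1}$, by (R2) at scale $K^2$. Also $\mathbb P(|\tau_i^\pm(0)|>t)=O(t^{-1/2})$. By Lemma 4, we can therefore choose $T=m^{O_A(1)}$ so that the following has probability $1-O(m^{-A})$: every $k\in B(0,K+1)$, and each of its $\tau_i^\pm(k)$, lies in $[-T,T]$.

Let $\Lambda=C\sqrt{\log m}$. Call $y$ *tame* if
$$|y_k-y_l|\le\Lambda\sqrt{|k-l|}\qquad\text{for all integers }k,l\in[-T,T].$$
By Gaussian tails and Lemma 7, we can choose $C$ so that $W$ and $Y$ are each tame with probability $1-O(m^{-A})$.

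*The search.* A *query* at $t$ reveals $y_t-y_0$. We search for $\tau_i^+(k)$ by a version of the walk-on-spheres method. Set $t_0=k$ and $h_j=y^i_{t_j}-y^i_k$. If $h_j<0$, return $t_j$. Otherwise set
$$t_{j+1}=t_j+\max\big(1,\lfloor h_j^2/\Lambda^2\rfloor\big).$$
If $y$ is tame, no skipped time in $[-T,T]$ has a value below $y^i_k$. The search for $\tau_i^-$ is symmetric.

For $y=W$ and $h_j\ge0$, we have
$$h_{j+1}+\Lambda=(h_j+\Lambda)(1+v_j\mathsf n_j).$$
Here $\mathsf n_j$ is a fresh standard normal variable, and $v_j$ lies between two constant multiples of $1/\Lambda$. Since $\mathbb E\sqrt{(1+v\mathsf n)_+}=1-v^2/8+O(v^3)$, there is $c>0$ with
$$\mathbb E\big[\sqrt{h_j+\Lambda};\ h_0,\dots,h_j\ge0\big]\le\sqrt\Lambda\,(1-c/\Lambda^2)^j.$$
So the search survives $j$ steps with probability at most $(1-c/\Lambda^2)^j$. W.o.p., every search started in $[-T,T]$ uses at most $\log^3m$ queries.

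*The algorithm.* Compute the ball by breadth-first exploration, using these searches. Declare failure if a query would leave $[-T,T]$, or if more than $K^{2d+3}$ queries would be needed. On tame input, any output is correct. On input $W$, with probability $1-O(m^{-A})$, the exploration stays in $[-T,T]$ and needs only $O(K^{2d+2}\log^3m)$ queries, so it does not fail.

*The comparison.* Count $0$ as queried. Let $E_S$ be the event that the set of queried times is exactly $S$, and that the algorithm fails or outputs a graph in $\mathcal A$. The events $E_S$ are disjoint. Each depends only on the increments of $y$ between consecutive points of $S$.

Since $|S|-1\le K^{2d+3}\le m^{b/5}$, Proposition 8 gives
$$\mathbb P(Y\in E_S,\ Y\text{ tame})\le3\,\mathbb P(W\in E_S).$$
Summing over $S$ proves the proposition. ∎

Take $\mathcal A$ to be the set of balls violating one of (R1)–(R4). Then $\mathcal H(Y)$ is $K$-regular, and Lemmas 5 and 9 give the following.

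**Corollary 11.** The graph $\mathcal G(Z(m\,\cdot))$ is $K$-regular when $m^{a/2}\le K\le m^a$.

## 7. Removing the coarse-graining

Let $G=\mathcal G(Z)$. Since $Z$ has unit steps, distinct $j,k$ are adjacent in $G$ exactly when an endpoint of $[j,j+1]$ and an endpoint of $[k,k+1]$ lie in a common class.

Class sizes have exponential tails. At each nonnegative time in $v_i(0)$, the next letter is an order of type $i$ with conditional probability $(1-p)/4$, and this ends the class. The numbers of positive and of negative elements of $v_i(0)$ have the same law, by stationarity. Hence degrees in $G$ also have exponential tails.

**Proposition 12.** The graph $G$ is $N$-regular as $N\to\infty$. Moreover, the following holds for every $\alpha\in[0,1/d)$.

$\mathbf V(\alpha)$: for every $\varepsilon>0$, w.o.p. $B(0,N^\alpha)$ is covered by $N^\varepsilon$ intervals of length $N$.

*Proof.* Define $\theta$ by $\theta/(1-\theta)=3a/4$. Put $m=\lceil N^{1-\theta}\rceil$ and $K=\lceil N^\theta\rceil$, so that $N\le mK\le2N$ for large $N$. Let $\pi(x)=\lfloor x/m\rfloor$, and call $I_k=\pi^{-1}(k)$ a *block*.

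The graph $G'=\mathcal G(Z(m\,\cdot))$ is the quotient of $G$ by the blocks. It is $K$-regular by Corollary 11. Below, properties are spread over $B'(0,K^{3/4})$, and $\delta>0$ is arbitrarily small.

**Step 1: (R1).** Let $\mathbf D(\alpha)$ be the statement that, for every $\varepsilon>0$, w.o.p. $[0,N]\subset B(0,N^{\alpha+\varepsilon})$. It is trivial for $\alpha=1$.

Assume $\mathbf D(\alpha)$, apply it at scale $m$, and spread it. The relevant blocks then have $G$-diameter at most $2m^{\alpha+\delta}$. Lifting paths from $G'$ gives
$$\pi^{-1}(B'(0,r))\subset B\big(0,3(r+1)m^{\alpha+\delta}\big)\qquad(r\le K^{3/4}).\tag{5}$$
With (R1) for $G'$, this gives $\mathbf D((1-\theta)\alpha+\theta/d)$. The iterates of this map converge to $1/d$, so $\mathbf D(1/d)$ holds.

**Step 2: $\mathbf V(\alpha)$ and (R2).** The degree bound gives $\mathbf V(0)$. Assume $\mathbf V(\alpha)$. W.o.p., each ball $B(x,m^\alpha)$ with $x\in I_0$ meets at most $N^\delta$ blocks. Being connected, it projects into $B'(0,N^\delta)$.

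Spread this property, and cut paths into pieces of length $\lfloor m^\alpha\rfloor$. W.o.p.,
$$\pi(B(0,tm^\alpha))\subset B'(0,3tN^\delta)\qquad(1\le t\le K^{1/2}).\tag{6}$$
Take $t=K^{1/d}$ and spread (R1) for $G'$. Each $k$ in the right side of (6) satisfies
$$[k,k+K]\subset B'(0,4N^\delta K^{1/d}).$$
By (R2) for $G'$, this ball has at most $N^{O(\delta)}K$ vertices. So any set of such $k$ with spacings greater than $K$ has at most $N^{O(\delta)}$ elements.

Hence $B(0,K^{1/d}m^\alpha)$ is covered by $N^{O(\delta)}$ intervals of length $N$. This proves $\mathbf V((1-\theta)\alpha+\theta/d)$. Iteration gives $\mathbf V(\alpha)$ for all $\alpha<1/d$.

In particular, for every $\varepsilon>0$, $|B(0,r)|\le r^{d+\varepsilon}$ w.o.p. as $r\to\infty$. Condition (R2) follows by a union bound over $r\ge N^\delta$ and monotonicity for smaller $r$.

**Step 3: setup for energies.** Put
$$\varrho=m^{1/d+\delta},\qquad L=N^{4\delta},\qquad U_k=B(km,\varrho+1).$$
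Use Step 1, inclusion (6) with $\alpha=1/d-\delta$ and $t=2m^{2\delta}$, and (R2) for $G'$. After spreading, w.o.p. every $k\in B'(0,K^{3/4})$ satisfies
$$I_k\subset B(km,\varrho),\qquad\pi(U_k)\subset B'(k,L),\qquad|B'(k,3L)|\le N^{O(\delta)}.\tag{7}$$

Let $S=B'(0,K^{1/d+\delta}+L)$ and $S^*=B'(0,K^{2/3})$. By (7), each vertex lies in at most $N^{O(\delta)}$ of the sets $U_k$ with $k\in S^*$. By (5),
$$U:=\bigcup_{k\in S}U_k\subset B(0,N^{1/d+O(\delta)}).$$

Let $\mathbf P(\zeta)$ and $\mathbf C(\zeta)$ denote (R3) and (R4) for $G$ at scale $N$, for all $\varepsilon$, with the energy factor $N^\varepsilon$ replaced by $N^{\zeta+\varepsilon}$. Both hold for $\zeta=1$, given Step 1. For $\mathbf P(1)$, use Cauchy–Schwarz along $0,1,\dots,N$. For $\mathbf C(1)$, use the indicator of $[0,N]$ and the degree bound.

We show that each statement with exponent $\zeta$ implies itself with exponent $(1-\theta)\zeta$. Iteration then proves (R3) and (R4).

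**Step 4: (R3).** Assume $\mathbf P(\zeta)$, apply it at scale $m$, and spread it. Given $f$, put $g(k)=f(km)$. If $k,l\in S$ are adjacent, some edge inside $U_k$ joins $I_k$ to $I_l$. Thus
$$|g(k)-g(l)|^2\le6m^{\zeta+\delta}\big(\mathcal E(f;U_k)+\mathcal E(f;U_l)\big).$$
The degree and overlap bounds give $\mathcal E'(g;S)\le N^{O(\delta)}m^\zeta\mathcal E(f;U)$. Also
$$\operatorname{osc}_{[0,N]}f\le\operatorname{osc}_{[0,K]}g+2\max_{0\le k\le K}\operatorname{osc}_{I_k}f.$$
Now (R3) for $G'$ yields $\mathbf P((1-\theta)\zeta)$.

**Step 5: (R4).** Assume $\mathbf C(\zeta)$, apply it at scale $m$, and spread it. For each $k\in S^*$ we obtain $\chi_k$, equal to $1$ on $I_k$, vanishing off $B(km,\varrho)$, and of energy at most $m^{\zeta+\delta}$. Let $g$ be the function given by (R4) for $G'$, with $\varepsilon=\delta$. Define
$$\tilde g(k)=\max_{B'(k,L)}g,\qquad f=\frac{\sum_{k\in S^*}\tilde g(k)\chi_k}{\max\big(1,\sum_{k\in S^*}\chi_k\big)}.$$

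The function $f$ takes values in $[0,1]$ and vanishes off $U$. If $\pi(x)\in S^*$, then $f(x)$ is a convex combination of values $\tilde g(k)$ with $k\in B'(\pi(x),L)$. Hence $f=1$ on $[0,N]$.

Consider an edge $\{x,y\}$ with $f(x)\ne f(y)$. Both ends lie in $U$, so they project into $S^*$. By (7), the indices $k$ with $\chi_k(x)+\chi_k(y)>0$ are within $G'$-distance $2L$ of one another. The weights of the two convex combinations differ in $\ell^1$ by at most $2\sum_k|\chi_k(x)-\chi_k(y)|$. With $\omega_k=\operatorname{osc}_{B'(k,3L)}g$, it follows that
$$|f(x)-f(y)|\le2\sum_{k\in S^*}\omega_k|\chi_k(x)-\chi_k(y)|.$$

This sum has at most $N^{O(\delta)}$ nonzero terms, and $\omega_k^2\le6L\,\mathcal E'(g;B'(k,3L))$. By Cauchy–Schwarz and (7),
$$\mathcal E(f)\le N^{O(\delta)}m^\zeta\sum_{k\in S^*}\omega_k^2\le N^{O(\delta)}m^\zeta\mathcal E'(g)\le N^{(1-\theta)\zeta+O(\delta)}.$$
This proves $\mathbf C((1-\theta)\zeta)$. ∎

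## 8. Proofs of the theorems

### From $G$ to the maps

Fix $C$ and $\delta$. By Proposition 12 and Lemma 4, w.o.p. all classes meeting $B_G(0,N^C)$ have size at most $N^\delta$. We work inside this ball, with $C$ large.

Each vertex of $\Gamma$ is a clique in $G$. Elements of adjacent vertices of $\Gamma$ are at $G$-distance at most $3$.

Conversely, let $j,k$ be adjacent in $G$. Then $v_1(j)$ and $v_1(k)$ are joined in $\Gamma$ by a path of length $O(N^\delta)$, whose vertices lie within bounded $G$-distance of $j$. In $Q$ one passes through the common class. In $M$, if that class is a face, one follows its boundary.

Therefore distances and volumes in $G$ and $\Gamma$ are comparable up to factors $N^{O(\delta)}$. Replacing edges by paths, as in Lemma 5, shows that the maps
$$F\mapsto F\circ v_1,\qquad f\mapsto\big(v\mapsto\max_{t\in v}f(t)\big)\tag{8}$$
increase energies in this region by a factor of at most $N^{O(\delta)}$.

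### Proof of Theorem 1

The volume bounds follow from (R1) and (R2). They also hold for the sum of the degrees in $B_r$.

By (R3), (8) and the Dirichlet principle, for every $\varepsilon>0$, w.o.p.
$$R_{\rm eff}(v_1(s)\leftrightarrow v_1(t))\le N^\varepsilon\qquad(0\le s,t\le N).\tag{9}$$
Take $N=\lceil r^{d+1}\rceil$. By the volume bound, some $v_1(t)$ with $0\le t\le N$ lies outside $B_r$. The root equals $v_1(0)$ or is adjacent to it. This gives the upper resistance bound.

For the lower bound, take $N=\lceil r^{d(1-\varepsilon/2)}\rceil$. The classes in $B_{r^{1-\varepsilon}}$ lie in $B_G(0,4r^{1-\varepsilon})$. By $\mathbf V(\alpha)$, this ball is covered w.o.p. by $N^\delta$ intervals $[x,x+N]$, with each $x$ in the ball.

Spread (R4), take the maximum of the corresponding functions, and transport it by (8). The result equals $1$ on $B_{r^{1-\varepsilon}}$ and has energy at most $r^{O(\delta)}$. Its support has radius at most $r^{1-\varepsilon/2+O(\delta)}$, which is less than $r$ for small $\delta$. This gives the lower bound. The middle inequality is Rayleigh monotonicity. ∎

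### Proof of Theorem 2

The rooted graph $(\Gamma,o)$ is reversible. Indeed, shifting time to a uniform element of $v_i(0)$ preserves the law of the word, by mass transport. For $Q$, a step of the walk then exchanges the two endpoints of the root edge. For $M$, it exchanges the step $[0,1]$ with its match. The matching is a shift-equivariant involution, so it also preserves the law.

We use the main theorem of Lee [L2], in the case of resistance exponent zero. It states the following for a reversible random graph. Suppose that almost surely the sum of the degrees in $B_r$ is $r^{d+o(1)}$. Suppose also that, for every $\varepsilon$, the resistance bounds of Theorem 1 almost surely hold for all large $r$. Then almost surely $P^{2n}(o,o)=n^{-1+o(1)}$, and the maximal displacement by time $n$ is $n^{1/d+o(1)}$.

Both hypotheses follow from the proof of Theorem 1 and Borel–Cantelli. Finally, Cauchy–Schwarz gives
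$$\mathbb P(\mathsf w_n\in B_r\mid\Gamma)^2\le P^{2n}(o,o)\sum_{v\in B_r}\deg v.$$
The right side tends to $0$ for $r=n^{1/d-\varepsilon}$, which proves the fixed-time statement. ∎

### Proof of Theorem 3

By a union bound, our estimates for $M$ hold w.o.p. around all times in $[0,2n]$, at all scales between $n^\delta$ and $2n$. By (A3), they still hold w.o.p. conditionally on $X(1,2n)=\emptyset$.

On this event, $M_n$ is a submap of $M$ that meets the remaining edges only at $v_1(0)$. Its distances and effective resistances therefore agree with those of $M$. The upper bounds follow from (R1), (R2) and (9), with monotonicity for balls of small radius.

The lower volume bound is trivial if $r^d\le n^\varepsilon$. Otherwise, any $t\in[0,2n]$ lies in a subinterval of $[0,2n]$ of length $N=\lfloor r^dn^{-\varepsilon/2}\rfloor$. Its image under $v_1$ has at least $Nn^{-\delta}$ vertices. It has diameter at most $N^{1/d}n^{O(\delta)}$, which is at most $r$ for small $\delta$.

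Finally, $M_n$ has at least $n^{1-\delta}$ vertices. The upper volume bound then gives the lower bound on its diameter. ∎

## References

[AFS] M. Ang, H. Falconet, X. Sun. Volume of metric balls in Liouville quantum gravity. *Electron. J. Probab.* 25 (2020).

[BC] I. Benjamini, N. Curien. Simple random walk on the uniform infinite planar quadrangulation: subdiffusivity via pioneer points. *Geom. Funct. Anal.* 23 (2013).

[BH] J. Bäumler, T. Hutchcroft. On self-similar random quotients of the line. arXiv:2610.39953.

[BLR] N. Berestycki, B. Laslier, G. Ray. Critical exponents on Fortuin–Kasteleyn weighted planar maps. *Comm. Math. Phys.* 355 (2017).

[CD] P. Chassaing, B. Durhuus. Local limit of labeled trees and expected volume growth in a random quadrangulation. *Ann. Probab.* 34 (2006).

[Ch] L. Chen. Basic properties of the infinite critical-FK random map. *Ann. Inst. Henri Poincaré D* 4 (2017).

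[CM] N. Curien, C. Marzouk. How fast planar maps get swallowed by a peeling process. *Electron. Commun. Probab.* 23 (2018).

[CS] P. Chassaing, G. Schaeffer. Random planar lattices and integrated superBrownian excursion. *Probab. Theory Related Fields* 128 (2004).

[DG] J. Ding, E. Gwynne. The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds. *Comm. Math. Phys.* 374 (2020).

[DMS] B. Duplantier, J. Miller, S. Sheffield. Liouville quantum gravity as a mating of trees. *Astérisque* 427 (2021).

[GH] E. Gwynne, T. Hutchcroft. Anomalous diffusion of random walk on random planar maps. *Probab. Theory Related Fields* 178 (2020).

[GHM] E. Gwynne, N. Holden, J. Miller. An almost sure KPZ relation for SLE and Brownian motion. *Ann. Probab.* 48 (2020).

[GHS] E. Gwynne, N. Holden, X. Sun. A mating-of-trees approach for graph distances in random planar maps. *Probab. Theory Related Fields* 177 (2020).

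[GM] E. Gwynne, J. Miller. Random walk on random planar maps: spectral dimension, resistance and displacement. *Ann. Probab.* 49 (2021).

[GMaS] E. Gwynne, C. Mao, X. Sun. Scaling limits for the critical Fortuin–Kasteleyn model on a random planar map I: cone times. arXiv:1502.00546.

[GMiS] E. Gwynne, J. Miller, S. Sheffield. Harmonic functions on mated-CRT maps. *Electron. J. Probab.* 24 (2019).

[GS] E. Gwynne, X. Sun. Scaling limits for the critical Fortuin–Kasteleyn model on a random planar map II: local estimates and empty reduced word exponent. arXiv:1505.03375.

[GSu] E. Gwynne, J. Sung. The Minkowski content measure for the Liouville quantum gravity metric. arXiv:2211.04701.

[Ho] N. Holden. The Tutte embedding of tree-weighted planar maps converges to Liouville quantum gravity. arXiv:2610.10501.

[L1] J. R. Lee. Conformal growth rates and spectral geometry on distributional limits of graphs. *Ann. Probab.* 49 (2021).

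[L2] J. R. Lee. Relations between scaling exponents in unimodular random graphs. arXiv:2007.06548.

[Sh] S. Sheffield. Quantum gravity and inventory accumulation. *Ann. Probab.* 44 (2016).

[Za] A. Yu. Zaitsev. Multidimensional version of the results of Komlós, Major and Tusnády for vectors with finite exponential moments. *ESAIM Probab. Stat.* 2 (1998).
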